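\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\avg}[1]{\operatorname*{avg}_{#1}}

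\begin{document}

\title{Compact complex manifolds whose Kobayashi indicatrices are ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact complex manifold is a quotient of the unit ball if and only if its Kobayashi indicatrix at every point is an ellipsoid. The Kobayashi metric is not assumed to be K\"ahler, or even differentiable. The proof rests on a sharp reverse Schwarz lemma for Hermitian metrics of Sobolev class. As an application, ball quotients are the only compact hyperbolic manifolds whose Kobayashi distance has an upper or a lower curvature bound in the sense of Alexandrov.
\end{abstract}

\maketitle

\section{Introduction}

The Kobayashi metric $k_X$ of a complex manifold $X$ assigns to each point $z$ a balanced set
$$
I_z=\{v\in T_zX : k_X(z;v)<1\},
$$
called the \emph{indicatrix} at $z$. For the unit ball, and hence for every manifold it covers, each indicatrix is an \emph{ellipsoid}, that is, the unit ball of a positive definite Hermitian form. In this paper we prove the converse for compact manifolds.

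\begin{theorem}\label{thm:main}
Suppose that $X$ is a compact connected complex manifold. The following are equivalent:
\begin{enumerate}
\item the Kobayashi indicatrix at every point of $X$ is an ellipsoid,
\item $k_X^2$ is a smooth K\"ahler metric of constant holomorphic sectional curvature $-4$,
\item $X$ is covered by the unit ball.
\end{enumerate}
\end{theorem}

Condition (1) concerns one tangent space at a time. It says nothing about how the ellipsoids vary with the point, and the general theory only guarantees that they vary continuously. So at the outset the metric has no curvature tensor, and even if it were smooth there would be no apparent reason for its torsion to vanish.

The problem of recognizing the ball from a Hermitian Kobayashi metric goes back to Wong~\cite{W1977}. Stanton~\cite{S1983} solved it for complete hyperbolic manifolds on which the Kobayashi metric is smooth and agrees with the Carath\'eodory metric at some point. Gaussier and Zimmer~\cite{GZ2022} proved that a bounded strongly pseudoconvex domain whose Kobayashi metric is K\"ahler is covered by the ball. Finsler variants, again under smoothness and K\"ahler type hypotheses, have appeared recently~\cite{GeZ2026,LLQ2026}.

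Extremal discs show that a smooth Hermitian Kobayashi metric has holomorphic sectional curvature at least $-4$, and the difficulty is the opposite inequality. In~\cite{S1983} and~\cite{GZ2022} it comes from bounded holomorphic functions, which in the second paper are supplied by Lempert's theory near the boundary. In Theorem~\ref{thm:main} there is no boundary, and we are given no bounded holomorphic function on the universal cover.

We will show that the lower curvature bound alone suffices. Call a Hermitian metric \emph{Sobolev} if its coefficients are continuous and have locally square integrable first derivatives. The Chern curvature of such a metric is defined as a distribution, so a lower bound on its holomorphic sectional curvature makes sense (see Section~\ref{subsec:sobolev}).

\begin{theorem}\label{thm:schwarz}
Suppose that $X$ is a compact connected complex manifold and $g$ is a Sobolev Hermitian metric on $X$ with holomorphic sectional curvature at least $-4$. Then either
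\begin{enumerate}
\item there is a holomorphic map $f:\Db\to X$ with $g(f'(0),f'(0))>1$, or
\item $g$ is a smooth K\"ahler metric of constant holomorphic sectional curvature $-4$.
\end{enumerate}
\end{theorem}

The Ahlfors--Schwarz lemma says that curvature at most $-4$ forces $g(f'(0),f'(0))\leq 1$ for every disc. Theorem~\ref{thm:schwarz} is a sharp statement in the reverse direction.

Compactness cannot simply be deleted from Theorem~\ref{thm:main}. Let $X$ be the unit ball of dimension at least two with one point removed. A disc $f$ in the ball with center in $X$ can be shrunk slightly and then replaced by $f(\zeta)+\zeta^2w$, where $w$ is small and generic, so that it misses the puncture. Thus $k_X$ is the restriction of the metric of the ball. However $X$ is simply connected and not Stein, so it is not covered by the ball. We do not know whether compactness can be replaced by completeness.

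\begin{remark}\label{rem:input}
We use one recent result, which is so far available as a preprint: a compact hyperbolic manifold has ample canonical bundle (Theorem~\ref{thm:ample}). It serves only to provide a K\"ahler--Einstein metric. It is therefore not needed when ampleness is known for another reason, for instance when $X$ is covered by a bounded domain.
\end{remark}

\subsection{An application} A hyperbolic manifold is a length space for its Kobayashi distance. The ball is negatively curved in this distance, and one would like to know how often the methods of comparison geometry are available.

\begin{question}
For which compact hyperbolic manifolds does the Kobayashi distance satisfy a curvature bound in the sense of Alexandrov?
\end{question}

Since Theorem~\ref{thm:main} requires no differentiability, it gives a complete answer.

\begin{corollary}\label{cor:alexandrov}
Suppose that $X$ is a compact connected hyperbolic manifold. If the Kobayashi distance has curvature locally bounded above, or locally bounded below, in the sense of Alexandrov, then $X$ is covered by the unit ball.
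\end{corollary}

\subsection{Ideas in the proofs} Suppose that every indicatrix is an ellipsoid and write $k_X^2=g$. Following extremal discs to first order shows that $g(v,v)$ is Lipschitz in the direction of $v$. As in Korn's inequality, this is an elliptic condition, and it makes $g$ a Sobolev metric. Following the same discs to second order gives a distributional form of Wong's curvature bound~\cite{W1977}. This reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:schwarz}.

To prove Theorem~\ref{thm:schwarz} we compare $g$ with the K\"ahler--Einstein metric $h$ in two ways. First, if alternative (1) fails, then $\det g\leq\det h$ at every point. For this we minimize the Nevanlinna characteristic of a disc minus the hyperbolic potential of its derivative at the origin, and compute a second variation. The idea of varying a disc of finite area along a frame that is unitary on the boundary circle is, to our knowledge, due to~\cite{OAI2026}. The $\bar\partial$-equation that arises is solved by the duality argument familiar from the corona theorem~\cite{G2007}.

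Second, the curvature bound gives an integral inequality in the opposite direction. As in the work of Gauduchon~\cite{Gau1984}, Balas~\cite{B1985} and Yang~\cite{Y2016}, Berger's averaging of the holomorphic sectional curvature produces the sum of two scalar curvatures, which differ by a derivative of the torsion. We integrate this sum against the volume form $(\det h)^2/\det g$. For this particular weight, all the terms involving derivatives of $g$ combine into a single square with the correct sign. This disposes of the torsion and of the lack of smoothness at the same time.

\section{Preliminaries}

We use the following notation.
\begin{itemize}
\item $X$ is a compact connected complex manifold of dimension $d\geq 1$, $\Db\subset\Cb$ is the unit disc, and $\Hol(\Db,X)$ is the space of holomorphic maps with the topology of locally uniform convergence.
\item Lebesgue measure is denoted by $\lambda$, and $\avg{\abs{\zeta}=r}$ is the mean value over a circle.
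\item In coordinates a Hermitian metric is written $g(v,w)=g_{i\bar j}v^i\bar w^j$, with summation over repeated indices. We set $g(v)=g(v,v)$ and define $g^{\bar ji}$ by $g_{i\bar j}g^{\bar jk}=\delta_i^k$.
\item For $v\in\Cb^d$ we write $\partial_v=v^k\partial_k$ and $\bar\partial_v=\bar v^l\partial_{\bar l}$.
\item The Kobayashi metric is normalized by $k_{\Db}(\zeta;1)=(1-\abs{\zeta}^2)^{-1}$.
\end{itemize}

\subsection{Compact hyperbolic manifolds}\label{subsec:hyperbolic} The following facts can be found in~\cite[Chapter 3]{K1998}. If $k_X$ is positive on non-zero vectors, then $X$ contains no non-constant entire curve, so $X$ is hyperbolic by Brody's theorem. In this case $\Hol(\Db,X)$ is compact and $k_X$ is continuous. Moreover, every $v$ with $k_X(z;v)=1$ is the derivative at the origin of some element of $\Hol(\Db,X)$.

The next theorem was conjectured by Kobayashi. It was proved for K\"ahler manifolds in~\cite{OAI2026} and in general by Qin and Tian.

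\begin{theorem}\cite[Theorem A]{QT2026}\label{thm:ample}
The canonical bundle of a compact hyperbolic complex manifold is ample.
\end{theorem}

By the theorem of Aubin~\cite{A1978} and Yau~\cite{Y1978}, a compact hyperbolic manifold therefore has a smooth K\"ahler metric $h$ satisfying
\begin{equation}\label{eqn:KE}
\partial_i\partial_{\bar j}\log\det h=(d+1)h_{i\bar j}.
\end{equation}
We call $h$ the K\"ahler--Einstein metric and write $\norm{v}^2=h(v)$. With this normalization, $h=k_X^2$ on a ball quotient.

For $f\in\Hol(\Db,X)$ define
$$
\Area(f)=\int_{\Db}\norm{f'}^2d\lambda
\qquad\text{and}\qquad
T(f)=\frac2\pi\int_{\Db}\log\frac1{\abs{\zeta}}\,\norm{f'}^2d\lambda .
$$
Both take values in $[0,\infty]$. The constant in $T$ is the one in Jensen's formula
\begin{equation}\label{eqn:jensen}
\avg{\abs{\zeta}=r}\phi-\phi(0)=\frac2\pi\int_{\abs{\zeta}<r}\log\frac r{\abs{\zeta}}\,\phi_{\zeta\bar\zeta}\,d\lambda .
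\end{equation}

\subsection{Sobolev Hermitian metrics}\label{subsec:sobolev} In a holomorphic chart, the Chern curvature of a smooth Hermitian metric is
$$
R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}g_{i\bar j}+g^{\bar qp}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j}.
$$
If $g$ is only Sobolev, we define
\begin{equation}\label{eqn:pairing}
\langle R_{i\bar jk\bar l},\phi\rangle=\int\Big(\partial_kg_{i\bar j}\,\partial_{\bar l}\phi+g^{\bar qp}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j}\,\phi\Big)d\lambda
\end{equation}
for every $\phi\in\Cc^0\cap W^{1,2}$ with compact support in the chart. This expression is continuous in the pair $(g,\phi)$ for the $\Cc^0\cap W^{1,2}$ norm.

We say that $g$ has \emph{holomorphic sectional curvature at least $-4$} if, in every holomorphic chart and for every constant vector $v\in\Cb^d$,
\begin{equation}\label{eqn:H}
R_{i\bar jk\bar l}\,v^i\bar v^jv^k\bar v^l+2g(v)^2\geq0
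\end{equation}
as a distribution. For a $\Cc^2$ metric this is the usual condition, normalized so that equality holds on the ball. By mollification, Equation~\eqref{eqn:H} may be tested against any non-negative compactly supported $\phi\in\Cc^0\cap W^{1,2}$.

\subsection{Unitary frames} We will use the factorization theorem of Wiener and Masani in the following form, see~\cite[Theorem 8.1.1]{PS1986}.

\begin{theorem}\label{thm:frames}
Suppose that $E$ is a holomorphic vector bundle with a smooth Hermitian metric over a neighborhood of $\overline{\Db}$. Then $E$ has a continuous frame over $\overline{\Db}$ which is holomorphic on $\Db$ and orthonormal at every point of $\partial\Db$.
\end{theorem}

\section{Deforming discs of bounded area}\label{sec:deform}

In this section we show that a disc can be deformed by an amount which depends only on a bound for its area.

Suppose that $X$ is hyperbolic, $A>0$, and $f$ is a holomorphic map from a neighborhood of $\overline{\Db}$ to $X$ with $\Area(f)\leq A$. Let $V_1,\dots,V_d$ be a frame of $f^*TX$ given by Theorem~\ref{thm:frames} for the metric $h$. \emph{All constants in this section depend only on $X$ and $A$.}

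\begin{proposition}\label{prop:deform}
There is a constant $\delta>0$ with the following property. For each $j$ there is a continuous map $F:\overline{\Db}\times\delta\Db\to X$, holomorphic on $\Db\times\delta\Db$, such that
$$
F(\zeta,0)=f(\zeta),\qquad \partial_tF(\zeta,0)=\zeta V_j(\zeta),\qquad F(0,t)=f(0).
$$
\end{proposition}

The estimates in the proof come from conformal invariance.

\begin{observation}\label{obs:mobius}
If $\gamma\in\Aut(\Db)$, then
$$
T(f\circ\gamma)\leq C\qquad\text{and}\qquad\int_{\Db}\frac{\norm{(f\circ\gamma)'}}{\abs{\zeta}}\,d\lambda\leq C.
$$
\end{observation}

\begin{proof}
On $\{\abs{\zeta}\leq1/2\}$ the derivative of $f\circ\gamma$ is uniformly bounded, because $\Hol(\Db,X)$ is compact. On the rest of the disc both weights are bounded, and $\Area(f\circ\gamma)=\Area(f)\leq A$.
\end{proof}

\begin{lemma}\label{lem:frames}
The sections $V_j$, and the sections of the dual frame, have norm at most $C$ on $\overline{\Db}$. Moreover,
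\begin{equation}\label{eqn:gram}
\det\big(h(V_i(0),V_j(0))\big)=e^{-(d+1)T(f)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ be one of these sections. The curvature of $h$ is bounded, so
$$
\big(\log\norm{s}^2\big)_{\zeta\bar\zeta}\geq-C\norm{f'}^2 .
$$
Also $\norm{s}=1$ on $\partial\Db$. So Equation~\eqref{eqn:jensen} gives $\log\norm{s(\gamma(0))}^2\leq C\,T(f\circ\gamma)$ for every $\gamma\in\Aut(\Db)$. The first assertion now follows from Observation~\ref{obs:mobius}.

The function $\phi=\log\det(h(V_i,V_j))$ vanishes on $\partial\Db$, and $\phi_{\zeta\bar\zeta}=(d+1)\norm{f'}^2$ by Equation~\eqref{eqn:KE}. Hence $\phi(0)=-(d+1)T(f)$.
\end{proof}

\begin{lemma}\label{lem:dbar}
There is a constant $C_1$ such that: if $\phi\in\Cc^0(\overline{\Db})$ and $\abs{\phi}\leq c\norm{f'}$, then there exists $w\in\Cc^0(\overline{\Db})$ with $w_{\bar\zeta}=\phi$ on $\Db$ in the sense of distributions, $w(0)=0$, and $\abs{w}\leq C_1c$.
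\end{lemma}

\begin{proof}
We may assume that $c=1$. Let $w_0$ be the Cauchy transform of $\phi$, which is a continuous solution. By the Hahn--Banach theorem and the F.~and M.~Riesz theorem, the distance in $\Cc^0(\partial\Db)$ from $w_0$ to the disc algebra is
$$
\sup_G\abs{\frac1{2\pi i}\int_{\partial\Db}w_0G\,d\zeta}=\sup_G\abs{\frac1\pi\int_{\Db}\phi\,G\,d\lambda},
$$
where $G$ ranges over the polynomials with $\avg{\abs{\zeta}=1}\abs{G}\leq1$. For such $G$, Carleman's inequality says that $\int_{\Db}\abs{G}^2d\lambda\leq\pi$ (see~\cite{V2003}). So the distance is at most $\sqrt{A/\pi}$. Subtracting an element of the disc algebra from $w_0$, we obtain a solution $w_1$ with $\abs{w_1}\leq\sqrt A$ on $\partial\Db$.

If $\gamma\in\Aut(\Db)$, then $\abs{(w_1\circ\gamma)_{\bar\zeta}}\leq\norm{(f\circ\gamma)'}$. So the Cauchy--Pompeiu formula at the origin and Observation~\ref{obs:mobius} give $\abs{w_1(\gamma(0))}\leq C$. Thus $\abs{w_1}\leq C$ on $\overline{\Db}$, and we take $w=w_1-w_1(0)$.
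\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deform}]
Fix, independently of $f$, finitely many holomorphic charts $\psi_\alpha$ covering $X$ and a subordinate partition of unity $\chi_\alpha$. For $y$ near $x$ define
$$
\ell(x,y)=\sum_\alpha\chi_\alpha(x)\,d(\psi_\alpha)_x^{-1}\big(\psi_\alpha(y)-\psi_\alpha(x)\big)\in T_xX .
$$
This map is smooth, and it is holomorphic in $y$. In any holomorphic chart it is a power series in $y-x$, with coefficients smooth in $x$, whose terms of degree at most one are exactly $y-x$. Hence $\ell(x,\cdot)$ has a holomorphic inverse $E(x,\cdot)$ on a ball of fixed radius in $T_xX$. Further,
$$
Q(x,\xi):=(\bar\partial_x\ell)\big(x,E(x,\xi)\big)
$$
is bounded, is holomorphic in $\xi$, and vanishes to second order at $\xi=0$. By the chain rule, if a small section $\xi$ of $f^*TX$ satisfies $\xi_{\bar\zeta}=Q(f,\xi)\overline{f'}$, then $E(f,\xi)$ is holomorphic.

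Use the frame $V_1,\dots,V_d$ to regard $\xi$ as a map to $\Cb^d$, and give $\Cb^d$ the maximum norm. By Lemma~\ref{lem:frames} and the Cauchy estimates, there is a constant $\rho>0$ such that for $\abs{\xi}<\rho$ the equation takes the form
\begin{equation}\label{eqn:nonlinear}
\xi_{\bar\zeta}=\sum_{\abs{I}\geq2}q_I(\zeta)\xi^I,\qquad\text{where}\quad\abs{q_I}\leq C\rho^{-\abs{I}}\norm{f'} .
\end{equation}
Here $I$ is a multi-index and each $q_I$ is continuous on $\overline{\Db}$. Set $\mu(y)=C\sum_{\abs{I}\geq2}(y/\rho)^{\abs{I}}$. By the implicit function theorem, the equation
$$
y=t+C_1\mu(y)
$$
has a convergent solution $y(t)=\sum_{m\geq1}y_mt^m$. Its coefficients are non-negative and $y_1=1$. Choose $\delta>0$ so that the series converges at $\delta$ and $y(\delta)<\rho/2$.

We solve Equation~\eqref{eqn:nonlinear} by a series $\xi=\sum_{m\geq1}\xi_m(\zeta)t^m$ with $\xi_m(0)=0$ and $\abs{\xi_m}\leq y_m$. Let $\xi_1(\zeta)=\zeta e_j$, where $e_j$ is the standard basis vector. For $m\geq2$, the coefficient of $t^m$ on the right side of Equation~\eqref{eqn:nonlinear} involves only $\xi_1,\dots,\xi_{m-1}$. By induction it is bounded by $\norm{f'}$ times the coefficient of $t^m$ in $\mu(y(t))$, which is $y_m/C_1$. So Lemma~\ref{lem:dbar}, applied to each component, provides $\xi_m$.

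The series converges uniformly on $\overline{\Db}\times\delta\Db$ and solves Equation~\eqref{eqn:nonlinear} for each $t$. Since $\xi_{\bar\zeta}$ is bounded, $\xi(\cdot,t)$ is locally in $W^{1,2}$ and the chain rule applies. Thus $F(\zeta,t)=E(f(\zeta),\xi(\zeta,t))$ is continuous and holomorphic in each variable, and it has the three stated properties.
\end{proof}

\section{The volume of the indicatrix}

In this section we show that an ellipsoid containing the indicatrix has at least the volume of the K\"ahler--Einstein unit ball. For a Hermitian form $b$ on $T_zX$, let $\det_hb$ denote its determinant in an $h$-orthonormal basis.

\begin{proposition}\label{prop:volume}
Suppose that $X$ is hyperbolic, $z\in X$, and $b$ is a positive definite Hermitian form on $T_zX$ with $b(v)\leq k_X(z;v)^2$ for all $v$. Then $\det_hb\leq1$.
\end{proposition}

It is enough to prove this for $cb$ with $0<c<1$, so we may assume that $b<1$ on $\overline{I_z}$. Then
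$$
P(v)=-\log\big(1-b(v)\big)
$$
is smooth on a neighborhood of $\overline{I_z}$. Let $\Lc_v$ denote its Levi form at $v$. The usual computation on the ball gives
\begin{equation}\label{eqn:MA}
\det\nolimits_h\Lc_v=e^{(d+1)P(v)}\det\nolimits_hb .
\end{equation}

For $f\in\Hol(\Db,X)$ with $f(0)=z$ define
$$
\Phi(f)=T(f)-P(f'(0)).
$$
These discs form a compact set, and $\Phi$ is lower semicontinuous by Fatou's lemma. Fix a minimizer $f$ and let $v=f'(0)$. Comparison with the constant disc shows that
\begin{equation}\label{eqn:negative}
\Phi(f)\leq0 .
\end{equation}
In particular $T(f)<\infty$. For $0<r<1$ let $f_r(\zeta)=f(r\zeta)$. By monotone convergence, $\Phi(f_r)\to\Phi(f)$ as $r\to1$.

\begin{lemma}\label{lem:area}
There exists $A>0$ such that $\Area(f_r)\leq A$ for all $0<r<1$.
\end{lemma}

\begin{proof}
The definition of $T$ and the minimality of $f$ give
$$
\frac2\pi\Area(f_r)\log\frac1r\leq T(f)-T(f_r)\leq P(v)-P(rv)\leq C(1-r),
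$$
and $1-r\leq\log(1/r)$.
\end{proof}

So the results of Section~\ref{sec:deform} apply to every $f_r$, with constants independent of $r$. Let $V^r_1,\dots,V^r_d$ be the corresponding frames.

\begin{lemma}\label{lem:second variation}
For each $j$ we have $\limsup_{r\to1}\Lc_{rv}\big(V^r_j(0)\big)\leq1$.
\end{lemma}

\begin{proof}
Let $F$ be the deformation of $f_r$ in Proposition~\ref{prop:deform}, write $F_t=F(\cdot,t)$, and fix $0<s\leq\delta/2$. The constants below are independent of $r$ and $s$.

Since $h$ is K\"ahler, $F^*h$ has a smooth potential $\phi$ on the bidisc $\Db\times\delta\Db$. By Equation~\eqref{eqn:jensen}, $T(F_t)$ is the increasing limit, as $\sigma\to1$, of
$$
T_\sigma(t):=\avg{\abs{\zeta}=\sigma}\phi(\zeta,t)-\phi(0,t).
$$
Because $F(0,t)$ is constant, $(T_\sigma)_{t\bar t}=\avg{\abs{\zeta}=\sigma}\norm{\partial_tF}^2$. By the Cauchy integral formula, $\partial_tF$ is continuous on $\overline{\Db}\times\delta\Db$. Applying Equation~\eqref{eqn:jensen} in the variable $t$ and letting $\sigma\to1$, we get
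$$
\avg{\abs{t}=s}T(F_t)-T(f_r)=\frac2\pi\int_{\abs{t}<s}\log\frac s{\abs{t}}\;\avg{\abs{\zeta}=1}\norm{\partial_tF(\zeta,t)}^2\,d\lambda(t).
$$
If $\abs{\zeta}=1$, then $F(\zeta,\cdot)$ is a holomorphic map $\delta\Db\to X$ whose derivative at the origin has norm one. Since $\Hol(\Db,X)$ is compact, $\norm{\partial_tF(\zeta,t)}^2\leq1+C\abs{t}$ for $\abs{t}\leq\delta/2$. Hence
\begin{equation}\label{eqn:T variation}
\avg{\abs{t}=s}T(F_t)\leq T(f_r)+s^2+Cs^3 .
\end{equation}

On the other hand, $t\mapsto F_t'(0)$ is a holomorphic map from $\delta\Db$ to the bounded set $\overline{I_z}$. At $t=0$ it has value $rv$ and derivative $V_j^r(0)$. So the Cauchy estimates and Taylor's theorem give
\begin{equation}\label{eqn:P variation}
\avg{\abs{t}=s}P(F_t'(0))\geq P(rv)+s^2\Lc_{rv}\big(V^r_j(0)\big)-Cs^3 .
\end{equation}
Since $\Phi(F_t)\geq\Phi(f)$ for all $t$, Equations~\eqref{eqn:T variation} and~\eqref{eqn:P variation} imply that
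$$
\Lc_{rv}\big(V^r_j(0)\big)\leq1+Cs+\frac{\Phi(f_r)-\Phi(f)}{s^2}.
$$
Now let $r\to1$ and then $s\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
By Equations~\eqref{eqn:gram} and~\eqref{eqn:MA} and Hadamard's inequality,
$$
e^{-(d+1)\Phi(f_r)}\det\nolimits_hb=\det\Big(\Lc_{rv}\big(V^r_i(0),V^r_j(0)\big)\Big)\leq\prod_{j=1}^d\Lc_{rv}\big(V^r_j(0)\big).
$$
Letting $r\to1$ and using Lemma~\ref{lem:second variation} and Equation~\eqref{eqn:negative}, we obtain $\det_hb\leq e^{(d+1)\Phi(f)}\leq1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:schwarz}}

Suppose that $g$ is a Sobolev Hermitian metric with holomorphic sectional curvature at least $-4$ and that alternative (1) fails. Then $g\leq k_X^2$. In particular $X$ is hyperbolic, and we let $h$ be its K\"ahler--Einstein metric. Define
$$
u=\log\frac{\det h}{\det g},\qquad\tr_gh=g^{\bar ji}h_{i\bar j},\qquad dm=e^{2u}\det g\,d\lambda .
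$$
These are independent of the chart. Fix finitely many charts covering $X$ and a smooth subordinate partition of unity $\chi_\alpha$. In the $\alpha$-th chart let $m_\alpha=\chi_\alpha e^{2u}\det g$, and set
$$
S(g)=\sum_\alpha\Big\langle R_{i\bar jk\bar l},\,\big(g^{\bar ji}g^{\bar lk}+g^{\bar li}g^{\bar jk}\big)m_\alpha\Big\rangle+2d(d+1)\int_Xdm .
$$

\begin{lemma}\label{lem:positive}
$S(g)\geq0$.
\end{lemma}

\begin{proof}
In a chart consider the Gaussian density $\gamma(z,v)=\pi^{-d}\det g(z)\,e^{-g_z(v)}$ on $\Cb^d$. Its fourth moments are
\begin{equation}\label{eqn:moments}
\int v^i\bar v^jv^k\bar v^l\,\gamma\,d\lambda(v)=g^{\bar ji}g^{\bar lk}+g^{\bar li}g^{\bar jk},\qquad\int g(v)^2\,\gamma\,d\lambda(v)=d(d+1).
\end{equation}
For each $v$ the function $m_\alpha\gamma(\cdot,v)$ is non-negative and compactly supported, and its $\Cc^0\cap W^{1,2}$ norm decays rapidly in $v$. Test Equation~\eqref{eqn:H} against it, integrate in $v$, and sum over $\alpha$.
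\end{proof}

Let $\Gamma^p_{ki}=g^{\bar qp}\partial_kg_{i\bar q}$ be the Christoffel symbols of the Chern connection, and let $\eta_k=\Gamma^i_{ki}-\Gamma^i_{ik}$ be the trace of its torsion. Then $\beta=\eta+2\partial u$ is a square integrable $(1,0)$-form on $X$.

\begin{lemma}\label{lem:square}
$\displaystyle S(g)=2(d+1)\int_X(d-\tr_gh)\,dm-\int_Xg^{\bar lk}\beta_k\overline{\beta_l}\,dm$.
\end{lemma}

\begin{proof}
We prove this identity for every Sobolev metric, with no assumption on its curvature. Both sides are continuous in $g$ for the $\Cc^0\cap W^{1,2}$ norm, so we may assume that $g$ is smooth. Then $R_{i\bar jk\bar l}=-g_{p\bar j}\partial_{\bar l}\Gamma^p_{ki}$, and hence
$$
\big(g^{\bar ji}g^{\bar lk}+g^{\bar li}g^{\bar jk}\big)R_{i\bar jk\bar l}=-g^{\bar lk}\partial_{\bar l}\big(\Gamma^i_{ki}+\Gamma^i_{ik}\big).
$$
Since $\Gamma^i_{ki}=\partial_k\log\det g$, we have
$$
\Gamma^i_{ki}+\Gamma^i_{ik}=2\partial_k\log\det g-\eta_k=2\partial_k\log\det h-\beta_k .
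$$
So by Equation~\eqref{eqn:KE},
\begin{equation}\label{eqn:scalar}
\big(g^{\bar ji}g^{\bar lk}+g^{\bar li}g^{\bar jk}\big)R_{i\bar jk\bar l}=g^{\bar lk}\partial_{\bar l}\beta_k-2(d+1)\tr_gh .
\end{equation}

Next, $\partial_lg^{\bar kl}=-g^{\bar ki}\Gamma^l_{li}$, and so $\partial_l(g^{\bar kl}\det g)=g^{\bar kl}\eta_l\det g$. Taking conjugates and including the weight gives
$$
\partial_{\bar l}\big(g^{\bar lk}e^{2u}\det g\big)=g^{\bar lk}\,\overline{\beta_l}\,e^{2u}\det g .
$$
Thus the divergence, with respect to $dm$, of the global vector field $g^{\bar lk}\beta_k\partial_{\bar l}$ is
$$
g^{\bar lk}\partial_{\bar l}\beta_k+g^{\bar lk}\beta_k\overline{\beta_l}.
$$
Its integral vanishes because $X$ is compact. Integrating Equation~\eqref{eqn:scalar} against $dm$ now proves the lemma.
\end{proof}

Lemmas~\ref{lem:positive} and~\ref{lem:square} imply that
$$
\int_X(\tr_gh-d)\,dm\leq0 .
$$
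On the other hand, Proposition~\ref{prop:volume} applied to $b=g_z$ says that $u(z)\geq0$ for all $z\in X$. So by the arithmetic--geometric mean inequality,
$$
\tr_gh\geq d\,e^{u/d}\geq d .
$$
These functions are continuous, so both inequalities are equalities at every point. Hence all the eigenvalues of $h$ with respect to $g$ equal one, that is, $g=h$.

In particular $g$ is smooth and K\"ahler, and $\beta=0$. The left side of Equation~\eqref{eqn:H} is now a continuous non-negative function of $(z,v)$. By Equations~\eqref{eqn:moments} and~\eqref{eqn:scalar}, its Gaussian average in $v$ is zero at every $z$. So it vanishes identically, and $g$ has constant holomorphic sectional curvature $-4$.

\section{Proof of Theorem~\ref{thm:main}}

The implication (2) $\Rightarrow$ (3) is the classification of complex space forms~\cite{H1953,I1954}. The implication (3) $\Rightarrow$ (1) holds because holomorphic coverings preserve the Kobayashi metric.

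We prove (1) $\Rightarrow$ (2). Suppose that $k_X(z;v)^2=g_z(v)$, where each $g_z$ is a positive definite Hermitian form. By Section~\ref{subsec:hyperbolic}, $X$ is hyperbolic and $g$ is continuous. By the definition of $k_X$, alternative (1) of Theorem~\ref{thm:schwarz} cannot hold. So it suffices to show that $g$ is Sobolev and has holomorphic sectional curvature at least $-4$.

Both statements are local. Fix a holomorphic chart $U\subset\Cb^d$, an open set $U'\Subset U$, and a non-zero $v\in\Cb^d$. The constants in this section may depend on these choices, and $\abs{\cdot}$ denotes a Euclidean norm.

For each $z\in U'$, rescaling an extremal disc gives a holomorphic map $f_z$ from the disc of radius $g_z(v)^{-1/2}$ to $X$ with $f_z(0)=z$ and $f_z'(0)=v$. Holomorphic maps do not increase the Kobayashi metric, so
\begin{equation}\label{eqn:extremal}
g_{f_z(\zeta)}\big(f_z'(\zeta)\big)\leq\frac{g_z(v)}{\big(1-g_z(v)\abs{\zeta}^2\big)^2}=g_z(v)+2g_z(v)^2\abs{\zeta}^2+O(\abs{\zeta}^4).
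\end{equation}
Since $\Hol(\Db,X)$ is compact, the maps $f_z$ send a fixed small disc into a fixed compact subset of $U$. Hence, uniformly in $z$,
\begin{equation}\label{eqn:taylor}
f_z(\zeta)=z+\zeta v+\tfrac12\zeta^2a+O(\abs{\zeta}^3),\qquad f_z'(\zeta)=v+\zeta a+\zeta^2b+O(\abs{\zeta}^3),
\end{equation}
where $a=a(z)$ and $b=b(z)$ are bounded vectors. We will not need them to depend measurably on $z$.

\begin{lemma}\label{lem:lipschitz}
The distribution $\partial_v\big(g(v)\big)$ is a bounded function on $U'$.
\end{lemma}

\begin{proof}
Let $\phi(z)=g_z(v)$. By Equations~\eqref{eqn:extremal} and~\eqref{eqn:taylor},
$$
\phi(f_z(\zeta))\leq\phi(z)+C\abs{\zeta}
$$
for all $z\in U'$ and all small $\zeta$. Now suppose that the segment from $z$ to $z+\zeta v$ lies in $U'$. For large $N$ define $z_0=z$ and $z_{n+1}=f_{z_n}(\zeta/N)$. Then $z_n=z+(n/N)\zeta v+O(1/N)$ for $n\leq N$, and $\phi(z_N)\leq\phi(z)+C\abs{\zeta}$. Letting $N\to\infty$ and using continuity, we obtain
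$$
\phi(z+\zeta v)\leq\phi(z)+C\abs{\zeta}.
$$
The same holds with the two endpoints exchanged. So the difference quotients of $\phi$ in the real directions $v$ and $iv$ are bounded.
\end{proof}

\begin{lemma}\label{lem:korn}
$g\in W^{1,p}_{\rm loc}(U)$ for every $p<\infty$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:lipschitz} says that $v^kv^i\bar v^j\partial_kg_{i\bar j}$ is locally bounded for each $v$. The coefficients of this polynomial in $(v,\bar v)$ are linear combinations of finitely many of its values. So for fixed $j$, the distributions
$$
B_{ki}=\partial_kg_{i\bar j}+\partial_ig_{k\bar j}
$$
are locally bounded. They satisfy
$$
2\,\partial_k\partial_lg_{i\bar j}=\partial_kB_{li}+\partial_lB_{ki}-\partial_iB_{kl}.
$$
Apply $\partial_{\bar k}\partial_{\bar l}$ and sum over $k$ and $l$. This expresses $\Delta^2g_{i\bar j}$, where $\Delta$ is the Euclidean Laplacian, as a sum of third derivatives of locally bounded functions. Interior $L^p$ regularity for $\Delta^2$ gives the lemma.
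\end{proof}

Fix $p>2d$. A continuous function in $W^{1,p}_{\rm loc}$ is differentiable almost everywhere, and its derivative is its weak derivative~\cite[Section 6.2]{EG1992}. At a point $x$ where $g$ is differentiable, let $Dg_x$ denote the real derivative and define
$$
\varepsilon_r(x)=\sup_{0<\abs{y}\leq r}\frac{\abs{g_{x+y}-g_x-Dg_x(y)}}{\abs{y}} .
$$

\begin{observation}\label{obs:remainder}
As $r\to0$, the functions $\varepsilon_r$ converge to zero in $L^1_{\rm loc}(U)$.
\end{observation}

\begin{proof}
They converge to zero almost everywhere. By Morrey's inequality, $\varepsilon_r\leq C\big(M(\abs{Dg}^p)\big)^{1/p}$ almost everywhere, where $M$ is a local Hardy--Littlewood maximal operator. This bound is locally integrable because $\abs{Dg}^p\in L^2_{\rm loc}$.
\end{proof}

\begin{lemma}\label{lem:curvature}
Equation~\eqref{eqn:H} holds on $U'$.
\end{lemma}

\begin{proof}
Let $\abs{\zeta}=r$ be small, let $x=z+\zeta v$, and for a suitable constant $C$ set
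$$
e(z,\zeta)=\varepsilon_{Cr}(z)+\varepsilon_{Cr}(x)+\abs{Dg_x-Dg_z}+r\big(1+\abs{Dg_z}\big).
$$
By Observation~\ref{obs:remainder} and the continuity of translation in $L^1$, the mean value $e_r(z)=\avg{\abs{\zeta}=r}e(z,\zeta)$ tends to zero in $L^1(U')$.

If $g$ is differentiable at $z$ and at $x$, then Equation~\eqref{eqn:taylor} gives
\begin{align*}
g_{f_z(\zeta)}&=g_x+Dg_z\big(\tfrac12\zeta^2a\big)+O(r^2e),\\
g_x&=g_z+\zeta\,(\partial_vg)_z+\bar\zeta\,(\bar\partial_vg)_z+O(re).
\end{align*}
Therefore
\begin{align*}
g_{f_z(\zeta)}\big(f_z'(\zeta)\big)={}&g_x(v)+r^2g_z(a)+2r^2\Real\,(\bar\partial_vg)_z(a,v)\\
&+2\Real\Big(\zeta g_z(a,v)+\zeta^2(\partial_vg)_z(a,v)+\zeta^2g_z(b,v)\Big)+Dg_z\big(\tfrac12\zeta^2a\big)(v)+O(r^2e).
\end{align*}
The explicit terms on the second line have mean value zero on the circle $\abs{\zeta}=r$. So for each small $r$ and almost every $z$, Equation~\eqref{eqn:extremal} implies that
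$$
\frac1{r^2}\Big(\avg{\abs{\zeta}=r}g_{z+\zeta v}(v)-g_z(v)\Big)\leq2g_z(v)^2-g_z(a)-2\Real\,(\bar\partial_vg)_z(a,v)+Ce_r(z).
$$
Write $(\bar\partial_vg)_z(a,v)=c_pa^p$, where $c_p=\bar v^j\bar v^l\partial_{\bar l}g_{p\bar j}$. Completing the square gives
$$
-g_z(a)-2\Real(c_pa^p)\leq g^{\bar qp}c_p\overline{c_q},
$$
and the right side no longer involves $a$. As $r\to0$, the difference quotient above converges to $\partial_v\bar\partial_v(g(v))$ as a distribution. Hence
$$
\partial_v\bar\partial_v\big(g(v)\big)\leq2g(v)^2+g^{\bar qp}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j}\,v^i\bar v^jv^k\bar v^l,
$$
which is Equation~\eqref{eqn:H}.
\end{proof}

By Lemmas~\ref{lem:korn} and~\ref{lem:curvature}, Theorem~\ref{thm:schwarz} applies to $g$. So $k_X^2$ is a smooth K\"ahler metric of constant holomorphic sectional curvature $-4$.

\section{Proof of Corollary~\ref{cor:alexandrov}}

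Let $\hat k(z;\cdot)$ be the norm on $T_zX$ whose closed unit ball is the convex hull of $\overline{I_z}$. Since $k_X$ is continuous and positive, so is $\hat k$. The Kobayashi distance $K_X$ is the integrated form of $\hat k$, see~\cite{K1990}. Hence, in a chart centered at $z$,
$$
\lim_{t\to0^+}\frac1tK_X(tx,ty)=\hat k(z;x-y)
$$
locally uniformly in $x,y\in\Cb^d$.

Suppose that $K_X$ has an upper or a lower curvature bound near $z$. Rescaling sends the bound to zero, so the normed space $(T_zX,\hat k)$ is non-positively or non-negatively curved~\cite{BBI2001}. Triangle comparison at the midpoint of a segment then gives one of the two parallelogram inequalities for all pairs $x,y$. Applying it to the pair $x+y,x-y$ gives the other. So $\hat k(z;\cdot)$ is Euclidean, and since it is invariant under multiplication by $i$, it is Hermitian.

Every point of its unit sphere is then an extreme point of the convex hull of the compact set $\overline{I_z}$, and so belongs to $\overline{I_z}$. Thus $k_X(z;\cdot)=\hat k(z;\cdot)$ and $I_z$ is an ellipsoid. Since $z$ was arbitrary, Theorem~\ref{thm:main} shows that $X$ is covered by the unit ball.

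\begin{thebibliography}{99}

\bibitem{A1978} T.~Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. (2) \textbf{102} (1978), 63--95.

\bibitem{B1985} A.~Balas, \emph{Compact Hermitian manifolds of constant holomorphic sectional curvature}, Math. Z. \textbf{189} (1985), 193--210.

\bibitem{BBI2001} D.~Burago, Yu.~Burago and S.~Ivanov, \emph{A course in metric geometry}, American Mathematical Society, 2001.

\bibitem{EG1992} L.~C. Evans and R.~F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{G2007} J.~B. Garnett, \emph{Bounded analytic functions}, revised first edition, Springer, 2007.

\bibitem{Gau1984} P.~Gauduchon, \emph{La $1$-forme de torsion d'une vari\'et\'e hermitienne compacte}, Math. Ann. \textbf{267} (1984), 495--518.

\bibitem{GZ2022} H.~Gaussier and A.~Zimmer, \emph{A metric analogue of Hartogs' theorem}, Geom. Funct. Anal. \textbf{32} (2022), 1041--1062.

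\bibitem{GeZ2026} X.~Ge and X.~Zhou, \emph{On strongly pseudoconvex K\"ahler--Berwald manifolds}, arXiv:2611.21573.

\bibitem{H1953} N.~S. Hawley, \emph{Constant holomorphic curvature}, Canad. J. Math. \textbf{5} (1953), 53--56.

\bibitem{I1954} J.~Igusa, \emph{On the structure of a certain class of Kaehler varieties}, Amer. J. Math. \textbf{76} (1954), 669--678.

\bibitem{K1990} S.~Kobayashi, \emph{A new invariant infinitesimal metric}, Internat. J. Math. \textbf{1} (1990), 83--90.

\bibitem{K1998} S.~Kobayashi, \emph{Hyperbolic complex spaces}, Springer, 1998.

\bibitem{LLQ2026} J.~Li, L.~Li and C.~Qiu, \emph{Rigidity of K\"ahler-Finsler metrics with constant radial curvature}, arXiv:2610.39989.

\bibitem{OAI2026} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PS1986} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford University Press, 1986.

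\bibitem{QT2026} X.~Qin and Y.~Tian, \emph{Hyperbolicity, canonical ampleness, and compact complex spaces of general type}, arXiv:2611.41453.

\bibitem{S1983} C.~M. Stanton, \emph{A characterization of the ball by its intrinsic metrics}, Math. Ann. \textbf{264} (1983), 271--275.

\bibitem{V2003} D.~Vukoti\'c, \emph{The isoperimetric inequality and a theorem of Hardy and Littlewood}, Amer. Math. Monthly \textbf{110} (2003), 532--536.

\bibitem{W1977} B.~Wong, \emph{On the holomorphic curvature of some intrinsic metrics}, Proc. Amer. Math. Soc. \textbf{65} (1977), 57--61.

\bibitem{Y2016} X.~Yang, \emph{Hermitian manifolds with semi-positive holomorphic sectional curvature}, Math. Res. Lett. \textbf{23} (2016), 939--952.

\bibitem{Y1978} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation. I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

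\end{thebibliography}

\end{document}
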